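\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\hat h}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[A Quadratic Rank Bound for Additive Structure]{A Quadratic Rank Bound for Additive Structure in $x$-Coordinates on Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a subgroup of rank $r\geq1$ of a complex elliptic curve $E$, for instance the Mordell-Weil group of a curve over $\Q$. Suppose that $x$-coordinates of points of $\Gamma$ fill a proportion $\rho$ of a $d$-dimensional proper generalized arithmetic progression. Over $\Q$, Choi bounded the number of such points by $A(E,d,\rho)^r$. Later work removed the dependence on $E$, but the bounds remained exponential in $r$. We prove the bound $C4^d\rho^{-1}r^2$, and also the dimension-free bound $C\rho^{-4}r^5$, with $C$ absolute. More generally, every finite set $S\subseteq x(\Gamma)$ satisfies $|S-S|\gg|S|^2/(r^2\log 2r)$. The proof applies the arithmetic Hodge index theorem to $E:y^2=f(x)$ and to the curves $z^2=f(t)f(t+b)$.
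\end{abstract}

\maketitle

\section{Introduction}

The $x$-coordinate of an elliptic curve does not respect addition. One therefore expects that points whose $x$-coordinates satisfy many additive relations are far from being dependent in the group law. This paper asks how large a rank such points must generate.

Throughout, $E$ is an elliptic curve given by a Weierstrass equation. Changing the equation changes $x$ by an affine substitution, which affects none of the theorems in this section. The rank of a subgroup $\Gamma\subseteq E(\C)$ is $\dim_\Q\Gamma\otimes\Q$, and $x(\Gamma)$ is the set of $x$-coordinates of its nonzero points.

The question goes back to Bremner \cite{Bre99}. In quantitative form, his conjecture says that if $E/\Q$ has rank $r$, then an arithmetic progression in $x(E(\Q))$ has at most $A^{1+r}$ terms, with $A$ absolute. An early case was treated by Bremner, Silverman and Tzanakis \cite{BST00}. Garc\'ia-Fritz and Past\'en \cite{GP21} proved the bound with $A$ depending on the $j$-invariant. The uniform Mordell-Lang theorem of Gao, Ge and K\"uhne \cite{GGK21} removes this dependence; see \cite{GP26a,GP26b}.

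A $d$-dimensional generalized arithmetic progression is a set
\[G=\{a_0+k_1a_1+\cdots+k_da_d\:|\:k_i\in\Z,\ 0\leq k_i<N_i\}\subseteq\C.\]
It is proper if $|G|=N_1\cdots N_d$. Choi extended the problem to dense subsets of such sets.

\begin{theorem}[Choi \cite{Cho25}]\label{Choi}
Let $E/\Q$ have rank $r\geq1$. If $\mathcal P\subseteq E(\Q)$ and $x(\mathcal P)$ is a subset of density at least $\rho$ of a $d$-dimensional proper generalized arithmetic progression in $\Q$, then $|\mathcal P|\leq A(E,d,\rho)^r$.
\end{theorem}

Choi's constant is effective, and his proof makes it independent of $E$ under Lang's height conjecture. Harrison, Mudgal and Schmidt \cite[Theorem~2.1]{HMS26}, using work of David and Philippon \cite{DP07}, then obtained unconditional uniform results for complex curves and subgroups $\Gamma$ of rank $r$. They show that the $k$-fold sumset of a finite set $S\subseteq x(\Gamma)$ has at least $c(k)^{1+r}|S|^k$ elements, and likewise that
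\begin{equation}\label{known}
|S-S|\geq c^{1+r}|S|^2 .
\end{equation}
This removes $E$ from the constant in Theorem~\ref{Choi}. They also show that a proper progression of any dimension contained in $x(\Gamma)$ has at most $C^{1+r}$ elements. Choi \cite{Cho26a,Cho26b} proved related sumset and energy bounds on abelian varieties.

All of these bounds are exponential in the rank. Our main theorem is polynomial in the rank, with an exponent that does not depend on $d$ or $\rho$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds. Let $E/\C$ be an elliptic curve, let $r\geq1$, and let $\Gamma\subseteq E(\C)$ be a subgroup of rank at most $r$. Let $d\geq1$ and $0<\rho\leq1$. Suppose that $\mathcal P\subseteq\Gamma\setminus\{O\}$ satisfies
\begin{enumerate}
\item $x(\mathcal P)\subseteq G$ for a $d$-dimensional proper generalized arithmetic progression $G$, and
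\item $|x(\mathcal P)|\geq\rho|G|$.
\end{enumerate}
Then
\[|\mathcal P|\leq C\min\left\{\frac{4^d}{\rho}\,r^2,\ \frac{1}{\rho^4}\,r^5\right\}.\]
\end{theorem}

For example, if $x(E(\Q))$ contains a proper progression with $N_1=\cdots=N_d=2$, then the rank is $\gg2^{d/5}$ for large $d$. The results quoted above give rank $\gg d$.

We deduce Theorem~\ref{main} from the following improvement of \eqref{known}. We write $2S-2S$ for $S+S-S-S$. All implied constants in this paper are absolute.

\begin{theorem}\label{difference}
Let $E$, $\Gamma$ and $r$ be as in Theorem~\ref{main}. Every finite set $S\subseteq x(\Gamma)$ satisfies
\begin{equation}\label{two_bounds}
|S-S|\gg\frac{|S|^2}{r^2\log 2r}\qquad\text{and}\qquad|2S-2S|\gg\frac{|S|^2}{r^2}.
\end{equation}
\end{theorem}

\begin{rmk}
Every progression $G$ lies in $x(\Gamma)$ for some $\Gamma\subseteq E(\C)$ of rank at most $|G|$. So for fixed $d$ and $\rho$, the best exponent of $r$ in Theorem~\ref{main} lies between $1$ and $2$. We expect it to be $1$, but we do not prove this. Our improvement concerns the rank: when $r$ is fixed and $\rho\to0$, the $k$-fold estimates of \cite{HMS26} give a better dependence on $\rho$.
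\end{rmk}

The consequences drawn in \cite{Cho25} also become quadratic in the rank. Let $\mathsf E(S)$ denote the number of solutions of $s_1+s_2=s_3+s_4$ in $S$.

\begin{corollary}\label{sumset_cor}
Let $\Gamma$ and $r$ be as in Theorem~\ref{main}, let $K\geq1$, and let $S\subseteq x(\Gamma)$ be finite. If $|S+S|\leq K|S|$ or $|S-S|\leq K|S|$, then $|S|\ll K^4r^2$.
\end{corollary}

\begin{corollary}\label{energy_cor}
In the same setting, if $\mathsf E(S)\geq|S|^3/K$, then $|S|\ll K^{O(1)}r^2$.
\end{corollary}

We now describe the proof. An exponential bound arises when one separates points by a fixed angle in the Mordell-Weil lattice and then packs spherical caps. We bound the largest eigenvalue of their Gram matrix instead. Write $E:y^2=f(x)$. If $x(P)\equiv x(P')$ modulo a prime, then $P\equiv\pm P'$, which attaches a sign to the pair and the prime. By the Hodge index theorem, a large eigenvalue forces these signs to have a negative bias. Products of two signs belonging to the same difference $x(P')-x(P)$ then have a positive bias. But these products are the signs of the curves $z^2=f(t)f(t+b)$, where the Hodge index theorem forbids a positive bias. No information about the ranks of these auxiliary curves is needed.

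The use of height pairings to prove gap principles is due to Mumford \cite{Mum65}. Our local inequality, Lemma~\ref{local}, is an instance of the Dirichlet principle for non-overlapping domains, as in Nehari \cite{Neh53}. Green functions of domains were combined with the Hodge index theorem by Bost \cite{Bos99}. The squaring step is modelled on the classical treatment of double character sums. To our knowledge, signed kernels on nested residue classes also appear in the recent square-root bound for the Erd\H{o}s-Tur\'an problem on prime factors of sums (Erd\H{o}s Problem~126), although we use no result from there. Points of very small height are handled by a theorem of \cite{GGK21}.

Section~\ref{Geometry} recalls the facts on heights that we need. Section~\ref{Gap} proves a signed gap principle for the curves $z^2=g(t)$, and Section~\ref{Bessel} derives the eigenvalue bound from it. Section~\ref{Reduction} reduces Theorems~\ref{main} and~\ref{difference} to one statement on small points and one on large points. These are proved in Sections~\ref{Proof1} and~\ref{Proof2}. Section~\ref{Applications} contains the applications.

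\section{Heights and the Mordell-Weil Lattice}\label{Geometry}

Let $F$ be a number field containing all the algebraic numbers under consideration. For a place $v$ of $F$, let $\C_v$ be the completion of an algebraic closure of $F_v$. Its absolute value $|\cdot|_v$ extends a standard absolute value of $\Q$. Put $n_v=[F_v:\Q_v]/[F:\Q]$. The Weil height is $h(a)=\sum_vn_v\log^+|a|_v$. It satisfies $h(1/a)=h(a)$ and $h(a\pm a')\leq h(a)+h(a')+\log2$.

\subsection{Mordell-Weil geometry}

Until the end of Section~\ref{Bessel}, $E$ is a Legendre curve
\[E:y^2=f(x)=x(x-1)(x-\lambda),\qquad\lambda\in\Qbar\setminus\{0,1\}.\]
For each $s\in\Qbar$ we fix a point $P_s=(s,y_s)\in E(\Qbar)$ and put
\[H(s)=h(s)+h(\lambda)+1.\]
Then
\begin{equation}\label{subadditive}
h(s\pm s')+1\leq H(s\pm s')\leq H(s)+H(s').
\end{equation}
The canonical height is $\hh(P)=\lim4^{-n}h(x(2^nP))$. The standard comparison with the Weil height (see \cite{Zim76}) gives
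\begin{equation}\label{comparison}
|\hh(P_s)-h(s)|\ll h(\lambda)+1 .
\end{equation}
The height $\hh$ is a positive definite quadratic form on $E(F)\otimes\R$. Real linear combinations of points are taken in this Euclidean space. For a real vector $w=(w_s)$ we write $\|w\|^2=\sum w_s^2$.

\begin{lemma}\label{trace}
Let $S\subseteq F$ be finite, and suppose that the points $P_s$, $s\in S$, generate a group of rank at most $r$. If $\beta\geq0$ and $\hh(\sum w_sP_s)\leq\beta\|w\|^2$ for all $w\in\R^S$, then $\sum_{s\in S}\hh(P_s)\leq r\beta$.
\end{lemma}
\begin{proof}
The Gram matrix of the $P_s$ has rank at most $r$ and eigenvalues at most $\beta$. Its trace is $\sum\hh(P_s)$.
\end{proof}

\subsection{N\'eron functions}\label{Neron}

Let $Y/F$ be a smooth, projective, geometrically connected curve with a rational function $t$. Let $R_1,\ldots,R_n\in Y(F)$ be distinct points at which $t$ is finite and unramified, and put $t_i=t(R_i)$. Let $D=\sum a_iR_i$ with $a_i\in\R$ and $\sum a_i=0$.

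At each place $v$, the divisor $D$ has a N\'eron function $\phi_v$ on $Y(\C_v)\setminus\{R_1,\ldots,R_n\}$. It is defined up to an additive constant and is linear in $D$. We normalize it to be $-\log|\xi|_v$ when $D=\operatorname{div}\xi$. Put
\[\phi_v^*(R_i)=\lim_{R\to R_i}\bigl(\phi_v(R)+a_i\log|t(R)-t_i|_v\bigr),\qquad I_v(D)=\sum_ia_i\phi_v^*(R_i).\]
We use the following standard facts.

\begin{enumerate}
\item[(N1)] If $v$ is archimedean, then $\phi_v$ is harmonic away from the $R_i$, and $\phi_v+a_i\log|t-t_i|_v$ extends harmonically across $R_i$.
\item[(N2)] If $v$ is non-archimedean, the same holds on the Berkovich curve over $\C_v$. Concretely, $\phi_v$ factors through the retraction onto a skeleton, which is a finite metric graph with an infinite ray towards each $R_i$. On this graph it is piecewise affine, its outgoing slopes at each point sum to zero, and its slope towards $R_i$ on the $i$th ray is $a_i$.
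\item[(N3)] We have $I_v(D)=0$ for almost all $v$, and
\[\sum_vn_vI_v(D)=-\hh_Y(D),\]
where $\hh_Y(D)\geq0$ is the N\'eron-Tate height of the class of $D$ in the Jacobian, with respect to twice the theta divisor. It is zero in genus $0$. For $Y=E$ it equals $\hh(\sum a_iR_i)$.
\end{enumerate}

For (N1) and (N3) see \cite{Ner65,Gro86}. Property (N3) is also the Hodge index theorem of Faltings and Hriljac \cite{Fal84,Hri85}. Property (N2) is the intersection formula for the local pairing, read on the dual graph of a semistable model; see \cite{CR93,Zha93,Thu05}.

The global formula is often stated only for two integral divisors with disjoint supports. To recover (N3) for integral $D$, choose $\xi\in F(Y)$ with leading term $(t-t_i)^{a_i}$ at each $R_i$. Then $I_v(D)$ is the local pairing of $D-\operatorname{div}\xi$ with $D$. The case of real $a_i$ follows because both sides of (N3) are quadratic forms.

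\section{A signed gap principle}\label{Gap}

\subsection{A local inequality}

A \emph{cell} in $\C_v$ is an open square if $v$ is archimedean, and an open disc $B(t_0,\tau)=\{t:|t-t_0|_v<\tau\}$ otherwise. Let $\gamma_Q(t,t')\geq0$ be the Green function of a cell $Q$, taken to be zero unless both points lie in $Q$. For $t\in Q$ put
\[\gamma_Q^*(t)=\lim_{t'\to t}\bigl(\gamma_Q(t,t')+\log|t-t'|_v\bigr).\]
On a non-archimedean disc of radius $\tau$ we have $\gamma_Q(t,t')=\log(\tau/|t-t'|_v)$ and $\gamma_Q^*=\log\tau$. For a square, monotonicity of the Green function in the domain gives $\gamma_Q^*(t)\geq\log\operatorname{dist}(t,\partial Q)$.

In the setting of Subsection~\ref{Neron}, a \emph{sheet} over $Q$ is the image of an analytic section $Q\to Y$ of the map $t$.

\begin{lemma}\label{local}
Suppose that $R_1,\ldots,R_n$ are covered by finitely many pairwise disjoint sheets $U$, lying over cells $Q(U)\subseteq\C_v$. Then
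\[I_v(D)\geq\sum_U\Biggl(\sum_{\substack{R_i,R_j\in U\\ i\neq j}}a_ia_j\gamma_{Q(U)}(t_i,t_j)+\sum_{R_i\in U}a_i^2\gamma^*_{Q(U)}(t_i)\Biggr).\]
\end{lemma}
\begin{proof}
Green functions converge under exhaustion of the domain. We may therefore replace each cell by a smoothly bounded, relatively compact subdomain if $v$ is archimedean, and by a slightly smaller disc with radius in $|\C_v^*|_v$ otherwise.

Define $\psi(R)=\sum_{R_i\in U}a_i\gamma_{Q(U)}(t_i,t(R))$ for $R\in U$, and $\psi=0$ outside the sheets. The singularities of $\phi_v$ and $\psi$ cancel. So $\eta=\phi_v-\psi$ extends to a continuous function which is harmonic away from the boundaries of the sheets. The left side of the asserted inequality minus the right side is $\sum_ia_i\eta(R_i)$.

Let $v$ be archimedean, and let $\omega_i$ be the harmonic measure from $R_i$ on the boundary of its sheet. Then $\eta$ is piecewise smooth, $-\Delta\eta=2\pi\sum a_i\omega_i$, and $\eta(R_i)=\int\eta\,d\omega_i$. By Green's formula,
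\[\sum_ia_i\eta(R_i)=-\frac1{2\pi}\int\eta\,\Delta\eta=\frac1{2\pi}\int|\nabla\eta|^2\geq0 .\]

Let $v$ be non-archimedean. Each sheet $U$ has a single boundary point $\zeta_U$ in the Berkovich curve. As $\eta$ is harmonic on the disc $U$, it is constant on $U\cup\{\zeta_U\}$. Enlarge the skeleton to contain the path from each $R_i\in U$ to $\zeta_U$. The slope of $\psi$ at $\zeta_U$ into $U$ is $\sum_{R_i\in U}a_i$. Writing $\Delta$ for the sum of outgoing slopes, we obtain $-\Delta\eta=\sum_U(\sum_{R_i\in U}a_i)\delta_{\zeta_U}$. Integration by parts on the graph gives
\[\sum_ia_i\eta(R_i)=-\int\eta\,\Delta\eta=\int(\eta')^2\geq0.\qedhere\]
\end{proof}

\subsection{Measures on cells}

For $u\in F^*$ we define a positive measure $\mu_{u,v}$ on the set of cells in $\C_v$ that contain both $0$ and $u$. It is essential that this measure does not depend on any curve.

If $v$ is non-archimedean, $\mu_{u,v}$ is the measure $d\tau/\tau$ on the discs $B(0,\tau)$ with $|u|_v<\tau\leq1$. Its mass is $\log^+|1/u|_v$.

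If $v$ is archimedean, we use a randomly translated dyadic grid. Identify $\C_v$ with $\R^2$. For $\theta\in\R^2/\Z^2$, let $\mathscr D_\theta$ be the family of squares
\[\theta+2^{-k}\bigl(m+(0,1)^2\bigr),\qquad k\geq0,\quad m\in\Z^2 .\]
For a square $Q$ with quarters $Q_1,\ldots,Q_4$, and for $t\neq t'$, put
\[k_Q(t,t')=\gamma_Q(t,t')-\sum_{i=1}^4\gamma_{Q_i}(t,t').\]
This is nonnegative by monotonicity. For $Q\in\mathscr D_\theta$ we have the finite telescoping sum
\begin{equation}\label{telescope}
\sum_{Q'\in\mathscr D_\theta,\ Q'\subseteq Q}k_{Q'}(t,t')=\gamma_Q(t,t').
\end{equation}
Define $\mu_{u,v}$ by $\int\Phi\,d\mu_{u,v}=\int\sum_{Q\in\mathscr D_\theta}k_Q(0,u)\Phi(Q)\,d\theta$, where $d\theta$ is the Haar probability measure. By translation invariance, for every $t$,
\begin{equation}\label{translation}
\int\Phi(t+Q)\,d\mu_{u,v}(Q)=\int\sum_{Q\in\mathscr D_\theta}k_Q(t,t+u)\Phi(Q)\,d\theta .
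\end{equation}
A unit square containing $0$ lies in the disc of radius $\sqrt2$ about $0$. So by \eqref{telescope}, the mass of $\mu_{u,v}$ is at most $\log^+(\sqrt2/|u|_v)\leq\log^+|1/u|_v+1$.

Let $\mu_u=\sum_vn_v\mu_{u,v}$, a measure on the disjoint union over $v$ of these sets of cells. Then
\begin{equation}\label{mass}
\int d\mu_u\leq h(u)+1 .
\end{equation}

\subsection{Signs}

Let $g\in F[t]$ be monic with all its roots in $F$. A square is \emph{admissible} for $g$ if it contains no root of $g$. A non-archimedean disc $B(t_0,\tau)$ is \emph{admissible} for $g$ if $B(t_0,\tau/|4|_v)$ contains no root of $g$. This does not depend on the choice of the centre $t_0$.

On an admissible cell, $g$ has two analytic square roots, and they vanish nowhere. For squares this holds by simple connectivity. For discs it holds because the binomial series for $\sqrt{1+X}$ converges when $|X|_v<|4|_v$.

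Let $R=(t,z)$ and $R'=(t+u,z')$ be $F$-points of $z^2=g(t)$ with $u\neq0$, and let $Q$ be a cell containing $0$ and $u$. We define $\sigma_g(R,R';Q)$ to be $0$ if $t+Q$ is not admissible for $g$. Otherwise it is $1$ if $R$ and $R'$ lie on the same branch of $\sqrt g$ over $t+Q$, and $-1$ if they lie on opposite branches. Put
\[\kappa_g(R,R')=\int\sigma_g(R,R';Q)\,d\mu_u(Q).\]

\subsection{The global inequality}

\begin{theorem}\label{gap_principle}
Let $g=\prod_{i=1}^m(t-\alpha_i)$ with $\alpha_i\in F$, and suppose that $g$ is not a square in $\Qbar[t]$. Let $Y$ be the smooth projective model of $z^2=g(t)$. Let $T\subseteq F$ be a finite set containing no root of $g$. For $t\in T$ let $R_t=(t,z_t)\in Y(F)$ and $\bar R_t=(t,-z_t)$. Then for every $w\in\R^T$,
\[\frac12\hh_Y\Bigl(\sum_tw_t(R_t-\bar R_t)\Bigr)+\sum_{t\neq t'}w_tw_{t'}\kappa_g(R_t,R_{t'})\leq\sum_tw_t^2\Bigl(6+\sum_{i=1}^mh(t-\alpha_i)\Bigr).\]
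\end{theorem}
\begin{proof}
Put $D=\sum w_t(R_t-\bar R_t)$ and fix $v$. Suppose that we are given admissible cells $Q_t\ni t$, for $t\in T$, any two of which are equal or disjoint. Choose a branch of $\sqrt g$ on each of these cells, and write $z_t=\epsilon_t\sqrt g(t)$ with $\epsilon_t=\pm1$. Over each cell lie two disjoint sheets. The coefficients of $D$ are $\epsilon_tw_t$ on one of them and $-\epsilon_tw_t$ on the other. Hence Lemma~\ref{local} gives
\begin{equation}\label{local_signed}
\frac12I_v(D)\geq\sum_{t\neq t'}w_tw_{t'}\epsilon_t\epsilon_{t'}\gamma_{Q_t}(t,t')+\sum_tw_t^2\gamma_{Q_t}^*(t).
\end{equation}
We now choose the cells. Put $\ell_v(t)=\sum_i\log^+|t-\alpha_i|_v^{-1}$.

If $v$ is non-archimedean, take $Q_t=B(t,\tau_t)$ with
\[\tau_t=\min\Bigl\{1,\ |4|_v\min_i|t-\alpha_i|_v\Bigr\}.\]
This is the largest admissible disc about $t$ of radius at most $1$. By maximality, any two of these discs are equal or disjoint. The definition of $\mu_{u,v}$ gives
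\[\epsilon_t\epsilon_{t'}\gamma_{Q_t}(t,t')=\int\sigma_g(R_t,R_{t'};Q)\,d\mu_{t'-t,v}(Q).\]
Moreover $-\gamma_{Q_t}^*(t)=-\log\tau_t\leq\ell_v(t)+\log|1/4|_v$.

If $v$ is archimedean, then for almost every $\theta$ no point of $T$ lies on the boundary of a square of $\mathscr D_\theta$. Take $Q_t$ to be the largest admissible square of $\mathscr D_\theta$ containing $t$. Again any two are equal or disjoint. The admissible squares of $\mathscr D_\theta$ containing $t$ are exactly the squares of $\mathscr D_\theta$ that contain $t$ and lie in $Q_t$. So \eqref{telescope} and \eqref{translation} give
\[\int\epsilon_t\epsilon_{t'}\gamma_{Q_t}(t,t')\,d\theta=\int\sigma_g(R_t,R_{t'};Q)\,d\mu_{t'-t,v}(Q).\]
For the diagonal term put $\tau=\min\{1,\min_i|t-\alpha_i|_v\}$, and choose $k$ with $\tau/4<2^{-k}\leq\tau/2$. The square of $\mathscr D_\theta$ of side $2^{-k}$ containing $t$ is admissible. The distance from $t$ to its boundary is $2^{-k}\delta$, where $\delta>a$ with probability $(1-2a)^2$ for $0\leq a\leq1/2$. The mean of $-\log\delta$ is $\log2+3/2$. Therefore
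\[-\int\gamma_{Q_t}^*(t)\,d\theta\leq\log(4/\tau)+\log2+\frac32\leq\ell_v(t)+4 .\]

Average \eqref{local_signed} over $\theta$ at the archimedean places, multiply by $n_v$, and sum over all $v$. By (N3) the left side becomes $-\frac12\hh_Y(D)$. Since $\sum_vn_v\ell_v(t)=\sum_ih(t-\alpha_i)$ and $4+\log4\leq6$, the theorem follows.
\end{proof}

\section{A Bessel inequality}\label{Bessel}

Theorem~\ref{gap_principle} bounds the quadratic form with coefficients $\kappa_g$ from above. To bound heights on $E$, we need to bound the form with coefficients $\kappa_f$ from below. We obtain this from the upper bounds for the polynomials $f(t)f(t+b)$.

For a finite set $S\subseteq\Qbar$ put
\[M(S)=\sum_{u\in(S-S)\setminus\{0\}}\bigl(h(u)+1\bigr).\]
Each difference is counted once, however many representations it has.

\begin{theorem}\label{bessel}
Let $S\subseteq\Qbar\setminus\{0,1,\lambda\}$ be finite and nonempty, and suppose that $H(s)\leq H$ for all $s\in S$. Then for every $w\in\R^S$,
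\[\hh\Bigl(\sum_{s\in S}w_sP_s\Bigr)\leq\Bigl(4H+3\sqrt{H\,M(S)}\Bigr)\|w\|^2 .\]
\end{theorem}
\begin{proof}
Let $F$ contain $\lambda$ and the coordinates of the points $P_s$, $s\in S$. For $s\in S$ we have
\begin{equation}\label{diagonal}
6+h(s)+h(s-1)+h(s-\lambda)\leq3h(s)+h(\lambda)+6+2\log2\leq8H .
\end{equation}
For $u\in S-S$ let $T_u=\{t\in S:t+u\in S\}$. For $u\neq0$ define
\[X_u(Q)=\sum_{t\in T_u}w_tw_{t+u}\,\sigma_f(P_t,P_{t+u};Q).\]
Apply Theorem~\ref{gap_principle} with $g=f$ and $T=S$. The divisor $P_s-\bar P_s$ corresponds to the point $2P_s$, so
\begin{equation}\label{first_moment}
2\hh\Bigl(\sum_sw_sP_s\Bigr)\leq8H\|w\|^2-\sum_{u\neq0}\int X_u\,d\mu_u .
\end{equation}

We claim that
\begin{equation}\label{second_moment}
\sum_{u\neq0}\int X_u^2\,d\mu_u\leq18H\|w\|^4 .
\end{equation}
Expand $X_u^2$ as a sum over pairs $t,t+b\in T_u$. This condition is equivalent to $t,t+u\in T_b$. Writing $t'=t+u$, the left side of \eqref{second_moment} becomes $\sum_{b\in S-S}\Sigma_b$, where
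\[\Sigma_b=\sum_{\substack{t,t'\in T_b\\t\neq t'}}w_tw_{t+b}w_{t'}w_{t'+b}\int\sigma_f(P_t,P_{t'};Q)\,\sigma_f(P_{t+b},P_{t'+b};Q)\,d\mu_{t'-t}(Q).\]
By \eqref{mass} and \eqref{subadditive}, each measure $\mu_{t'-t}$ has mass at most $2H$. Hence $\Sigma_0\leq2H\|w\|^4$.

Now let $b\neq0$ and $g_b(t)=f(t)f(t+b)$. The two factors are distinct monic squarefree polynomials, so $g_b$ is not a square. For $t\in T_b$, the point $R_t=(t,y_ty_{t+b})$ lies on $z^2=g_b(t)$, and $g_b(t)\neq0$. A cell $t+Q$ is admissible for $g_b$ if and only if both $t+Q$ and $t+b+Q$ are admissible for $f$. In that case the product of branches of $\sqrt{f(\cdot)}$ and $\sqrt{f(\cdot+b)}$ is a branch of $\sqrt{g_b}$. So in all cases
\[\sigma_f(P_t,P_{t'};Q)\,\sigma_f(P_{t+b},P_{t'+b};Q)=\sigma_{g_b}(R_t,R_{t'};Q).\]
Thus the integral in $\Sigma_b$ equals $\kappa_{g_b}(R_t,R_{t'})$. Apply Theorem~\ref{gap_principle} to $g_b$ and $T_b$ with the weights $w_tw_{t+b}$, and discard the nonnegative height term. Using \eqref{diagonal} for $t$ and for $t+b$, we get
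\[\Sigma_b\leq16H\sum_{t\in T_b}w_t^2w_{t+b}^2 .\]
The sum of these bounds over $b\neq0$ is at most $16H\|w\|^4$. This proves \eqref{second_moment}.

By \eqref{mass}, the measures $\mu_u$ with $u\in(S-S)\setminus\{0\}$ have total mass at most $M(S)$. The Cauchy-Schwarz inequality and \eqref{second_moment} give
\[\Bigl|\sum_{u\neq0}\int X_u\,d\mu_u\Bigr|\leq\sqrt{18H\,M(S)}\,\|w\|^2 .\]
Inserting this in \eqref{first_moment} completes the proof.
\end{proof}

\section{Reduction of Theorem~\ref{main}}\label{Reduction}

\begin{proof}[Proof of Theorem~\ref{main} assuming Theorem~\ref{difference}]
Put $S=x(\mathcal P)$ and $n=|S|$. Then $|\mathcal P|\leq2n$ and $|G|\leq n/\rho$. We have
\[|2S-2S|\leq\prod_i(4N_i-3)\leq4^d|G|\leq4^dn/\rho .\]
So the second bound in \eqref{two_bounds} gives $n\ll4^dr^2/\rho$.

Let $\alpha=\log_23$. The convex function $N^\alpha-2N+1$ vanishes at $N=1$ and $N=2$, so it is nonnegative at all positive integers. Hence
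\[|S-S|\leq\prod_i(2N_i-1)\leq|G|^\alpha\leq(n/\rho)^\alpha .\]
The first bound in \eqref{two_bounds} gives $n^{2-\alpha}\ll\rho^{-\alpha}r^2\log2r$. Since $\alpha<8/5$, we have $\alpha/(2-\alpha)<4$ and $2/(2-\alpha)<5$. Therefore $n\ll\rho^{-4}r^5$.
\end{proof}

We split Theorem~\ref{difference} according to the size of the canonical height. In the next two statements $E$ is a Legendre curve over $\Qbar$.

\begin{theorem}\label{small_points}
There is an absolute constant $c_0>0$ with the following property. If $S\subseteq\Qbar$ is finite and $\hh(P_s)\leq c_0(h(\lambda)+1)$ for all $s\in S$, then $|S-S|\gg|S|^2$.
\end{theorem}

\begin{theorem}\label{large_points}
Let $S\subseteq\Qbar$ be finite, with $\hh(P_s)>c_0(h(\lambda)+1)$ for all $s\in S$. If the points $P_s$, $s\in S$, generate a group of rank at most $r$, where $r\geq1$, then \eqref{two_bounds} holds.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{difference} assuming Theorems~\ref{small_points} and~\ref{large_points}]
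After a change of Weierstrass equation, $E$ is in Legendre form with $\lambda\in\C$. For $s\in S$ choose $P_s\in\Gamma$ with $x(P_s)=s$. Let $\mathcal R\subseteq\C$ be the $\Qbar$-algebra generated by $\lambda$, by $1/(\lambda(\lambda-1))$, by the coordinates of the $P_s$, and by the numbers $1/(s-s')$ for distinct $s,s'\in S$. The Legendre equation defines an elliptic curve over $\mathcal R$, and $P_s\in E(\mathcal R)\subseteq E(\C)$.

By the Nullstellensatz there is a $\Qbar$-algebra homomorphism $\pi:\mathcal R\to\Qbar$. It induces a group homomorphism from $E(\mathcal R)$ to the Legendre curve with parameter $\pi(\lambda)$. So the images of the $P_s$ generate a group of rank at most $r$. The map $\pi$ is injective on $S$, and it cannot increase $|S-S|$ or $|2S-2S|$. We may therefore assume that $\lambda$ and $S$ are algebraic.

Now at least half of the elements of $S$ form a set to which Theorem~\ref{small_points} or Theorem~\ref{large_points} applies. Since $S-S\subseteq2S-2S$, either case gives \eqref{two_bounds}.
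\end{proof}

\begin{rmk}
The constants in Theorem~\ref{small_points} come from \cite{GGK21}, and we do not claim that they are effective. The proof of Theorem~\ref{large_points} works for any positive $c_0$ and is effective in terms of $c_0$. For $E/\Q$ and $\Gamma=E(\Q)$, one may take $c_0=1$ and bound the number of small points by Northcott's theorem. So Theorem~\ref{main} also holds in that case with an effective constant $C$ depending only on $E$.
\end{rmk}

\section{Proof of Theorem~\ref{small_points}}\label{Proof1}

We use the case of curves in abelian surfaces of the New Gap Principle.

\begin{theorem}[{Gao-Ge-K\"uhne \cite[Theorem~1.2]{GGK21}}]\label{GGK}
For each $e\geq1$ there are constants $c_1(e),c_2(e)>0$ such that the following holds. Let $\mathcal A/\Qbar$ be an abelian surface with an ample line bundle $L$. Let $Z\subseteq\mathcal A$ be an irreducible curve with $\deg_LZ\leq e$ which is not a translate of an elliptic curve. Then at most $c_2(e)$ points $P\in Z(\Qbar)$ satisfy
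\[\hh_{L\otimes[-1]^*L}(P)\leq c_1(e)\max\{1,h_{\mathrm{Fal}}(\mathcal A)\}.\]
\end{theorem}

Take $\mathcal A=E\times E$ and $L=\mathcal O(\{O\}\times E+E\times\{O\})$. The height in Theorem~\ref{GGK} is then $(P,P')\mapsto\hh(P)+\hh(P')$. Since $j_E$ is a fixed nonconstant rational function of $\lambda$, the comparison between $h(j_E)$ and the Faltings height \cite{Sil86} gives
\[h(\lambda)+1\ll h(j_E)+1\ll\max\{1,h_{\mathrm{Fal}}(\mathcal A)\}.\]

For $u\in\Qbar^*$ let $Z_u\subseteq\mathcal A$ be the closure of the affine curve $x(P')=x(P)+u$. These curves are also used in \cite{GP26b}. None of $f(t)$, $f(t+u)$ and $f(t)f(t+u)$ is a square. Hence $Z_u$ is irreducible and both projections to $E$ have degree $2$, so $\deg_LZ_u=4$. Some root of $f(t+u)$ is not a root of $f(t)$. Above this root, the first projection from the normalization of $Z_u$ is ramified. So $Z_u$ has geometric genus at least $2$, and Theorem~\ref{GGK} applies with $e=4$.

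Consequently, if $c_0$ is a sufficiently small absolute constant and $S$ is as in Theorem~\ref{small_points}, each $u\neq0$ has at most $c_2(4)$ representations $u=s'-s$ with $s,s'\in S$. For nonempty $S$ this gives
\[|S-S|\geq1+\frac{|S|(|S|-1)}{c_2(4)}\gg|S|^2,\]
which proves Theorem~\ref{small_points}.\qed

\section{Proof of Theorem~\ref{large_points}}\label{Proof2}

\subsection*{Setting}

Let $S$ be as in Theorem~\ref{large_points}, and put $n=|S|$. We may assume $n\geq3$. The set $S$ contains no root of $f$, since the roots correspond to torsion points. By \eqref{comparison} and the hypothesis, $\hh(P_s)\gg H(s)$ for all $s\in S$.

Suppose that $S'\subseteq S$ satisfies $H/2\leq H(s)\leq H$ for all $s\in S'$. Then Theorem~\ref{bessel} and Lemma~\ref{trace} give
\begin{equation}\label{one_scale}
|S'|\ll r\Bigl(1+\sqrt{M(S')/H}\Bigr).
\end{equation}
As $M(S')\leq2H|S'-S'|$, this settles the case where all heights are comparable. It remains to combine different ranges of heights.

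For $j\geq1$ put
\[S_j=\{s\in S:2^{j-1}\leq H(s)<2^j\}.\]
For a finite set $J$ of indices put $U_J=\bigcup_{j\in J}(S_j-S_j)$. If $u\in S_j-S_j$, then $h(u)+1\leq2^{j+1}$ by \eqref{subadditive}. Hence
\[\sum_{j\in J}\frac{M(S_j)}{2^j}\leq\sum_{u\in U_J}\ \sum_{j:\,2^{j+1}\geq h(u)+1}\frac{h(u)+1}{2^j}\leq4|U_J| .\]
Apply \eqref{one_scale} to each $S_j$ and use the Cauchy-Schwarz inequality. We obtain
\begin{equation}\label{many_scales}
\sum_{j\in J}|S_j|\ll r\Bigl(|J|+\sqrt{|J|\,|U_J|}\Bigr).
\end{equation}

\subsection{The bound for $S-S$}

Order $S$ by increasing $H(s)$. Let $B$ consist of the first $\lfloor n/3\rfloor$ elements and $A$ of the last $\lfloor n/3\rfloor$. Put
\[H_B=\max_{s\in B}H(s),\qquad H_A=\min_{s\in A}H(s).\]
Let $C_1\geq2$ be an absolute constant, chosen below.

Suppose first that $H_A\leq C_1r^2H_B$. Let $J$ be the set of $j$ such that $S_j$ meets $S\setminus(A\cup B)$. Then $|J|\ll\log2r$, and also $|J|\leq n\leq|S-S|$. By \eqref{many_scales},
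\[\frac n3\leq\sum_{j\in J}|S_j|\ll r\sqrt{|J|\,|S-S|}\ll r\sqrt{|S-S|\log2r},\]
as required.

Suppose now that $H_A>C_1r^2H_B$. Fix $\delta\in A-B$, and put $A'=A\cap(B+\delta)$ and $k=|A'|$. Every $u\in A'-A'$ lies in $B-B$, so $h(u)+1\leq2H_B$. This gives $M(A')\leq2k^2H_B$. It also gives
\[H(s')\leq H(s)+2H_B\leq2H(s)\qquad\text{for all }s,s'\in A'.\]
So \eqref{one_scale} applies to $A'$ with $H=\max_{s\in A'}H(s)>C_1r^2H_B$. It yields
\[k\ll r+\frac{k}{\sqrt{C_1}},\]
with an implied constant independent of $C_1$. If $C_1$ is large enough, then $k\ll r$. Thus every element of $A-B$ has $O(r)$ representations, and
\[|S-S|\geq|A-B|\gg n^2/r .\]
This proves the first bound in \eqref{two_bounds}.

\subsection{The bound for $2S-2S$}

Let $j_1>j_2>\cdots>j_m$ be the indices $j$ for which $S_j\neq\emptyset$. For $\ell\geq0$ with $2^\ell\leq m$, put
\[J_\ell=\{j_i:2^\ell\leq i<2^{\ell+1},\ i\leq m\}.\]
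We claim that
\begin{equation}\label{translates}
4^\ell|U_{J_\ell}|\ll|2S-2S| .
\end{equation}
This is clear for $\ell\leq5$, because $U_{J_\ell}\subseteq2S-2S$. For $\ell\geq6$ put $k=\lfloor2^\ell/5\rfloor-1$, and choose $s_p\in S_{j_{5p}}$ for $1\leq p\leq k$. It suffices to show that the sets
\[s_p-s_q+U_{J_\ell}\subseteq2S-2S,\qquad1\leq p<q\leq k,\]
are pairwise disjoint.

Suppose that $s_p-s_q+u=s_{p'}-s_{q'}+u'$, with $(p,q)\neq(p',q')$ and $u,u'\in U_{J_\ell}$. Let $i=\min\{p,p'\}$ if $p\neq p'$, and $i=\min\{q,q'\}$ otherwise. The equation expresses $s_i$ as a signed sum of at most seven elements $s\in S$, each lying in some $S_j$ with $j\leq j_{5i}-5$. Each of these satisfies $H(s)<H(s_i)/16$. This contradicts \eqref{subadditive}, and \eqref{translates} follows.

By \eqref{many_scales} and \eqref{translates},
\[n=\sum_\ell\sum_{j\in J_\ell}|S_j|\ll r\sum_\ell\Bigl(2^\ell+2^{-\ell/2}|2S-2S|^{1/2}\Bigr).\]
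Applying \eqref{translates} to the largest $\ell$, and using $|U_{J_\ell}|\geq1$, we see that $\sum_\ell2^\ell\ll|2S-2S|^{1/2}$. Hence $n\ll r|2S-2S|^{1/2}$. This completes the proof of Theorem~\ref{large_points}, and with it the proofs of Theorems~\ref{difference} and~\ref{main}.\qed

\section{Applications}\label{Applications}

In this section $E$, $\Gamma$ and $r$ are as in Theorem~\ref{main}.

\subsection{Density inside generalized arithmetic progressions}

Choi \cite{Cho25} deduced from Theorem~\ref{Choi} that $x(E(\Q))$ has density tending to zero in large progressions of fixed dimension. The following bound shows that this remains true when the curve varies, as long as the rank is $o(|G|^{1/2})$.

\begin{corollary}
Every $d$-dimensional generalized arithmetic progression $G\subseteq\C$, proper or not, satisfies
\[|x(\Gamma)\cap G|\ll2^d\,r\,|G|^{1/2}.\]
\end{corollary}
\begin{proof}
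The set $2G-2G$ is covered by $4^d$ translates of $G$. Apply the second bound of Theorem~\ref{difference} to $S=x(\Gamma)\cap G$.
\end{proof}

\subsection{Small sumsets}

\begin{proof}[Proof of Corollary~\ref{sumset_cor}]
Under either hypothesis, the Pl\"unnecke-Ruzsa inequality \cite[Chapter~6]{TV06} gives $|2S-2S|\leq K^4|S|$. By Theorem~\ref{difference}, $|S|^2\ll r^2K^4|S|$.
\end{proof}

\subsection{Large additive energy}

\begin{proof}[Proof of Corollary~\ref{energy_cor}]
The Balog-Szemer\'edi-Gowers theorem \cite[Section~2.5]{TV06} provides $S'\subseteq S$ with $|S'|\gg K^{-O(1)}|S|$ and $|S'-S'|\ll K^{O(1)}|S'|$. Apply Corollary~\ref{sumset_cor} to $S'$.
\end{proof}

\end{document}
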